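\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\IH}{I\!H}
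\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}

\begin{document}

\title[Cohomology of the Fomin--Kirillov algebras]
{The cohomology of the Fomin--Kirillov algebras is not finitely generated for $n\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal part of the cohomology algebra of the Fomin--Kirillov algebra $\EE_n$ is the quadratic dual $\EE_n^!$, which is always Noetherian. We prove that the full cohomology algebra is not finitely generated for any $n\geq 6$, and that $\EE_n$ has a finite Gr\"obner basis if and only if $n\leq 5$. For $n\geq 7$ we show that $\Ext^i_{\EE_n}(\kk,\kk)$ is infinite-dimensional for every $i\geq 43$, so $\EE_n$ is neither of type $\mathrm{FP}_\infty$ nor coherent. The proofs use two operators on the intersection cohomology of Hurwitz spaces, which add and remove a node. With $m$ branch points their commutator is $n(n-1)+(6-n)m$. The Hodge--Riemann relations turn this identity into the nonvanishing of cohomology classes far from the diagonal.
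\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{sec0}

In this article $\kk$ is a field of characteristic zero. Graded algebras are connected and have finite-dimensional homogeneous components.

\smallskip
Fomin and Kirillov introduced the following algebras as a model for Schubert calculus.

\begin{definition}[$\EE_n$, $\BB_n$] \cite{FK}\label{def0.1}
For $n\geq2$, the algebra $\EE_n$ has generators $x_{ij}=-x_{ji}$ of degree one, for $1\leq i\neq j\leq n$, and relations
\[
x_{ij}^2=0,\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},
\]
where the indices in each relation are distinct. It is a braided Hopf algebra over the symmetric group $S_n$ \cite{MS}. We write $\BB_n$ for its Nichols algebra quotient.
\end{definition}

For $n\leq5$ the algebra $\EE_n$ is finite-dimensional and equals $\BB_n$; see \cite{FK,MS,GG}. The question of its dimension for $n\geq6$ \cite[Problem~2.2]{FK} was settled only in 2026. Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin proved that $\BB_6$ is infinite-dimensional, by reduction to characteristic three \cite{AAHLRV}. Independently, Y.~Zhang found by computer a nonzero primitive element of degree $14$ in $\EE_6$ \cite{Zh}.

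\smallskip
These results leave open the structure of the cohomology algebra
\[
\Ext^*_{\EE_n}(\kk,\kk)=\bigoplus_{i,m}\Ext^{i,m}_{\EE_n}(\kk,\kk),
\]
where $i$ is the homological degree and $m$ the internal degree. Indeed, an infinite-dimensional quadratic algebra can have very small cohomology, as polynomial rings do. \c{S}tefan and Vay computed this algebra for $n=3$ and found it to be finitely generated \cite{SV}. For $n=4$, Herscovich and Li constructed a projective resolution of $\kk$ \cite{HL}, and Chang studied the cohomology through Igusa zeta functions \cite{Ch}. For general $n$, Walton and J.~J.~Zhang examined the diagonal subalgebra $\EE_n^!=\bigoplus_i\Ext^{i,i}_{\EE_n}(\kk,\kk)$ as a first step toward the whole \cite{WZ}. They proved that it is Noetherian, finite over its center, and of Gelfand--Kirillov dimension $\lfloor n/2\rfloor$.

\smallskip
Our main result shows that finiteness fails off the diagonal for every $n\geq6$. For a graded algebra $C$, put
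\[
t_i(C)=\sup\{m\mid \Ext^{i,m}_C(\kk,\kk)\neq0\},
\]
which may be infinite. When $t_i(C)=O(i)$, the algebra $C$ is said to have \emph{finite rate} \cite{Ba}.

\begin{theorem}\label{thm0.2}
Let $C$ be $\EE_n$ or, more generally, any graded algebra through which the map $\EE_n\to\BB_n$ factors.
\begin{enumerate}
\item If $n\geq6$ and $\theta<2$, then the sequence $t_i(C)/i^{\theta}$ is unbounded. In particular, $C$ has infinite rate.
\item If $n\geq7$ and $i>n(n-1)/(n-6)$, then for every $k\geq0$,
\[
\dim\Ext^{i,i+2k}_C(\kk,\kk)\ \geq\ \max\{2,\ \dim(\EE_n^!)_i-\dim(\EE_n^!)_{i-2}\}.
\]
\end{enumerate}
\end{theorem}

Recall that $C$ is of \emph{type $\mathrm{FP}_\infty$} if $\kk$ has a resolution by finitely generated free $C$-modules. We say that $C$ \emph{has a finite Gr\"obner basis} if its ideal of relations has one for some finite set of homogeneous generators and some monomial order.

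\begin{corollary}\label{cor0.3}
The following statements hold.
\begin{enumerate}
\item For $n\geq6$, the algebra $\Ext^*_{\EE_n}(\kk,\kk)$ is neither finitely generated nor Noetherian.
\item $\EE_n$ has a finite Gr\"obner basis if and only if $n\leq5$.
\item For $n\geq7$ and $i\geq43$, the space $\Ext^i_{\EE_n}(\kk,\kk)$ is infinite-dimensional. So $\EE_n$ is not of type $\mathrm{FP}_\infty$, and it is not coherent.
\end{enumerate}
\end{corollary}

A finite-dimensional graded algebra has finite rate, as the bar complex shows. So the hypothesis $n\geq6$ in Theorem~\ref{thm0.2}(1) is sharp, and the theorem strengthens the infinite-dimensionality of $\EE_n$ and $\BB_n$ obtained in \cite{AAHLRV,Zh}. We use neither paper. We do not decide whether $\EE_6$ is of type $\mathrm{FP}_\infty$.

\smallskip
The proof is geometric. Ellenberg, Tran and Westerland related quantum shuffle algebras to Hurwitz spaces \cite{ETW}. Kapranov and Schechtman then identified the homology of a Nichols algebra with intersection cohomology \cite{KS}. In our case the relevant variety $Y_m$ is a partial compactification of the space of $n$-sheeted covers of the line with $m$ simple branch points. Let $M_m$ be its intersection cohomology, taken equivariantly for the scaling of the line, with equivariant parameter $\hbar$. Gluing two sheets of a cover at a point gives operators $\gamma\colon M_m\to M_{m+2}$ and $\rho\colon M_{m+2}\to M_m$. The number six comes from their commutator.

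\begin{theorem}\label{thm0.4}
For all $n\geq2$ and $m\geq0$, we have $\rho\gamma-\gamma\rho=L_m\hbar$ on $M_m$, where
\[
L_m:=n(n-1)+(6-n)m.
\]
\end{theorem}

Thus $\gamma$ and $\rho$ satisfy the relations of $\mathfrak{sl}_2$ when $n\neq6$, and those of a Heisenberg algebra when $n=6$. We apply powers of $\gamma$ to diagonal classes. The Hodge--Riemann relations show that enough of the resulting classes are nonzero, and an obstruction argument lifts them from $\BB_n$ to $\EE_n$.

\smallskip
Several ideas come from earlier work. Computing a commutator of correspondences by a self-intersection is Nakajima's method for Hilbert schemes \cite{Na}. Finkelberg and Kuznetsov constructed a Lie algebra action by correspondences for spaces of quasimaps \cite{FiKu}. The operator $\gamma$ is modeled on the commutator with a divided power in Lusztig's quantum groups \cite{Lu}, and $\rho$ on the stabilization map of Ellenberg, Venkatesh and Westerland \cite{EVW}.

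\smallskip
Section~\ref{sec1} contains the preliminaries, and Theorem~\ref{thm0.4} is proved in Section~\ref{sec2}. Theorem~\ref{thm0.2} and Corollary~\ref{cor0.3} are proved in Section~\ref{sec3}. Some open questions are collected in Section~\ref{sec4}.

\section{Preliminaries on Hurwitz spaces and perverse sheaves}\label{sec1}

Write $\Tor^C_{i,m}$ for $\Tor^C_{i,m}(\kk,\kk)$, the dual space of $\Ext_C^{i,m}(\kk,\kk)$. To prove Theorem~\ref{thm0.2}, it is enough to bound from below the rank of
\begin{equation}\label{E1.1}
\Tor^{\EE_n}_{i,m}\longrightarrow\Tor^{\BB_n}_{i,m},
\end{equation}
because this map factors through $\Tor^C_{i,m}$. Both algebras are defined over $\mathbb Q$, so the rank does not depend on $\kk$. From now on we take $\kk=\C$. We first remove some signs.

\begin{notation}[$T$, $d$, $A$, $B$]\label{not1.2}
Let $T$ be the set of transpositions in $S_n$, and put $d=|T|=\binom n2$. Let $V$ be the Yetter--Drinfeld module with basis $\{v_\tau\}_{\tau\in T}$ and braiding $c(v_\sigma\otimes v_\tau)=-v_{\sigma\tau\sigma}\otimes v_\sigma$. Let $B$ be the Nichols algebra of $V$. Let $A$ be its quadratic cover, the braided Hopf algebra generated by $V$ with relations $\ker(1+c)$.
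\end{notation}

\begin{lemma}\label{lem1.3}
For $n\geq4$, the map \eqref{E1.1} is isomorphic to the natural map $\Tor^A_{i,m}\to\Tor^B_{i,m}$.
\end{lemma}

\begin{proof}
The algebra $\EE_n$ is the quadratic cover of $\BB_n$ \cite{MS}. By \cite{Ve}, there is a $2$-cocycle $\phi$ on $S_n$ such that $\BB_n$ is obtained from the $S_n$-graded algebra $B$ by twisting the product by $\phi$. The same twist takes $A$ to $\EE_n$. If $u_r$ has $S_n$-degree $g_r$, multiply $[u_1|\cdots|u_i]$ by $\prod_r\phi(g_1\cdots g_{r-1},g_r)$. This identifies the bar complex of the twisted algebra with that of the original one, naturally in the algebra.
\end{proof}

\begin{notation}[$X_m$, $Y_m$, $\II_m$]\label{not1.4}
We fix the following geometric objects.
\begin{itemize}
\item $X_m\cong\C^m$ is the space of effective divisors of degree $m$ on $\C$, stratified by the multiplicities of their points. Its open stratum is $\Conf_m$.
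\item $\Hur_m\to\Conf_m$ is the covering with fiber $T^m$ and the Hurwitz action of the braid group. A point over $D$ is an $n$-sheeted cover of $\C$, simply branched over $D$, whose sheets are numbered over large positive real numbers. The cover need not be connected.
\item $Y_m$ is the normalization of $X_m$ in $\Hur_m$. The map $Y_m\to X_m$ is finite of degree $d^m$.
\item $\II_m$ is the direct image on $X_m$ of the intersection complex of $Y_m$.
\end{itemize}
Intersection complexes are normalized to be the constant sheaf in degree zero on the smooth locus. Thus $\II_m[m]$ is perverse.
\end{notation}

We use the standard properties of perverse sheaves \cite{BBD}, of equivariant derived categories \cite{BL}, and of mixed Hodge modules \cite{Sa1,Sa2}. Kapranov and Schechtman prove an equivalence between connected graded braided bialgebras and factorizable systems of perverse sheaves on the spaces $X_m$. We need the following case.

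\begin{theorem}\label{thm1.5} \textup{\cite[\S3.3]{KS}}
There are perverse sheaves $F^A_m$ and $F^B_m$ on $X_m$, constructible for the above stratification, and morphisms $\pi_m\colon F_m^A\to F_m^B$ with the following properties. Here $C$ is $A$ or $B$.
\begin{enumerate}
\item $F^B_m=\II_m[m]$, and $\pi_m$ is an isomorphism over $\Conf_m$.
\item $H^{-i}(X_m,F^C_m)=\Tor^C_{i,m}$, and this is also the stalk cohomology at any divisor $m\cdot x$. The morphism $\pi_m$ induces the natural map on $\Tor$.
\item Near a divisor $\sum_rm_rx_r$ with distinct $x_r$, the sheaf $F^C_m$ is the external product of the sheaves $F^C_{m_r}$. This is compatible with $\pi$ and, over $\Conf_m$, with concatenation of tuples of transpositions.
\end{enumerate}
\end{theorem}

In particular, $\Tor^B_{i,m}=\IH^{m-i}(Y_m)$. Since $B$ is generated in degree one and $A$ is quadratic, we have
\begin{equation}\label{E1.6}
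\Tor^B_{i,m}=0\ \text{ for } i<\min(m,2),\qquad
\Tor^A_{i,m}=0\ \text{ for } i<\min(m,3).
\end{equation}

\begin{lemma}\label{lem1.7}
The map $\Tor^A_{i,m}\to\Tor^B_{i,m}$ is bijective if $i=m$ or if $m\leq4$.
\end{lemma}

\begin{proof}
The diagonal depends only on the quadratic relations. For the second case, it suffices to show that $B$ needs no relations in degrees $m=3,4$, that is, $\Tor^B_{2,m}=0$.

A component of $Y_m$ is a product, with one factor for each nontrivial orbit of the monodromy group on the sheets. A factor with $r\leq4$ branch points involves at most $r+1\leq5$ sheets, so it is a component of $Y_r$ for $n=5$. As $\BB_5=\EE_5$ is quadratic, this factor contributes only homological degrees $\geq\min(r,3)$. Homological degrees add in the K\"unneth formula, so their sum is at least $3$ when $m\geq3$.
\end{proof}

\begin{notation}[$\hbar$, $M_m$, $\PP_m$, $P^k_m$]\label{not1.8}
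Let $\G=\C^*$ act on $\C$ through $t\mapsto t^{n!}$. The action on $X_m$ lifts to $Y_m$, because the full twist acts on $T^m$ with order dividing $n!$. Let $\hbar\in H^2_\G(\C)$ be the class of the origin. We normalize weights so that the coordinate on $\C$ has weight one. Then the divisor of a function of weight $w$ has class $w\hbar$. Put
\[
M_m=H^*_\G(X_m,\II_m)=\IH^*_\G(Y_m).
\]
Verdier duality gives a pairing $\II_m\otimes\II_m\to\C_{X_m}$, which over $\Conf_m$ is multiplication followed by summation over the fiber. Denote the induced pairing on $M_m$ by $\tr(uv)\in\C[\hbar]$. The coordinates of $X_m$ have weights $1,\dots,m$, so its equivariant integral is
\[
(u,v):=\frac{\tr(uv)}{m!\,\hbar^m}.
\]
For $m\geq1$, each component of $Y_m$ is an affine cone. Let $\PP_m$ be the quotient by $\G$ of the complement of the vertices. It is projective of dimension $m-1$, and $\hbar$ is an ample class on it. For $2k<m$, let $P^k_m$ be the space of real primitive classes of Hodge type $(k,k)$ in $\IH^{2k}(\PP_m)$. Put $P^0_0=\mathbb R$, and $P^k_m=0$ in all other cases.
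\end{notation}

\begin{lemma}\label{lem1.9}
The following statements hold.
\begin{enumerate}
\item $M_m$ is a free $\C[\hbar]$-module, and $M_m/\hbar M_m=\IH^*(Y_m)$. The real classes of type $(k,k)$ in $M_m^{2k}$ form the space $\bigoplus_{l\leq k}\hbar^{k-l}P^l_m$. Reduction modulo $\hbar$ embeds $P^k_m\otimes\C$ in $\Tor^B_{m-2k,m}$.
\item The spaces $P^k_m$ are pairwise orthogonal. After setting $\hbar=1$, the form $(-1)^k(\ ,\ )$ is positive definite on $P^k_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $m\geq1$. The costalk of the intersection complex at a vertex lies in degrees $>m$, so $M^j_m=\IH^j(\PP_m)$ for $j<m$. The group $\IH^j(Y_m)$ vanishes for $j\geq m$, and for $j<m$ it is the cokernel of $\hbar$ on $\IH^*(\PP_m)$ in degree $j$. By hard Lefschetz, the primitive cohomology of $\PP_m$ maps isomorphically onto $\IH^*(Y_m)$. The Leray--Hirsch theorem now gives (1).

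On the weighted projective space of $X_m$ we have $\int\hbar^{m-1}=1/m!$. So if $u\in P^k_m$ and $v\in P^l_m$ are supported on one component, then the value of $(u,v)$ at $\hbar=1$ is a positive multiple of $\int_{\PP_m}uv\,\hbar^{m-1-k-l}$. Part (2) therefore follows from primitivity and the Hodge--Riemann relations for intersection cohomology \cite{Sa1,dCM}.
\end{proof}

\section{Node operators and Proof of Theorem~\ref{thm0.4}}\label{sec2}

We first construct $\gamma$ and $\rho$ as morphisms of sheaves. We then compute a self-intersection, using covers with at most three branch points. Finally we show that nothing else contributes to the commutator.

\begin{notation}[$\mu$, $\JJ_m$, $\widetilde\delta_m$, $q$, $\nu$]\label{not2.1}
Define
\[
\mu\colon X_m\times\C\to X_{m+2},\qquad (D,x)\mapsto D+2x,
\]
and put $\JJ_m=\II_m\boxtimes\C_{\C}$. The map $\mu$ is finite and birational onto the discriminant $\Delta\subset X_{m+2}$. Let $\Delta^\circ$ be the open stratum of $\Delta$. The variety $Y_{m+2}$ is smooth over $\Conf_{m+2}\cup\Delta^\circ$.

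Let $\delta$ be the part of the preimage of $\Delta^\circ$ on which the two colliding transpositions are equal. Their product is trivial, so a point of $\delta$ consists of a cover in $\Hur_m$, a point $x$ that is not a branch point, and an unordered pair of sheets over $x$. Let $\widetilde\delta_m$ be the normalization of $X_m\times\C$ in $\delta$. There are finite maps
\[
Y_m\times\C\ \xleftarrow{\ q\ }\ \widetilde\delta_m\ \xrightarrow{\ \nu\ }\ Y_{m+2}.
\]
The map $q$ forgets the pair of sheets and has degree $d$.
\end{notation}

Let $j$ be the inclusion of $\Conf_{m+2}$ in $X_{m+2}$. Since $j$ is affine, there is an exact sequence of perverse sheaves
\[
0\to\II_{m+2}[m+2]\to j_*j^*\II_{m+2}[m+2]\to Q_{m+2}\to0.
\]
For any complex $\mathcal G$ supported on $\Delta$, it gives
\begin{equation}\label{E2.2}
\Hom(\mathcal G,\II_{m+2}[m+3])=\Hom(\mathcal G,Q_{m+2}).
\end{equation}

\begin{lemma}\label{lem2.3}
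There are $\G$-equivariant morphisms
\[
\gamma\colon\JJ_m\to\mu^!\II_{m+2}[2],\qquad \rho\colon\mu^*\II_{m+2}\to\JJ_m
\]
with the following properties.
\begin{enumerate}
\item Over $\Delta^\circ$, the morphism $\gamma$ is pullback along $q$ followed by the Gysin map of $\delta$, and $\rho$ is restriction to $\delta$ followed by summation over the fibers of $q$.
\item Over any analytic open subset of $X_m\times\C$, they are the only morphisms satisfying \textup{(1)}.
\item They are transposes under Verdier duality. Up to a Tate twist, they are morphisms of mixed Hodge modules.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu^!\II_{m+2}[m+3]=\mu^!Q_{m+2}$, and this lies in perverse degrees $\geq0$. So a candidate for $\gamma$ is a morphism of perverse sheaves from $\JJ_m[m+1]$ to ${}^pH^0\mu^!Q_{m+2}$. The source has no nonzero quotient supported on a nowhere dense subvariety. This proves (2) for $\gamma$.

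For existence, note that the mixed Hodge module $Q_{m+2}$ has weights $\geq m+3$. It is pure of weight $m+3$ along $\Delta^\circ$, because $Y_{m+2}$ and its boundary divisor are smooth there. The Hodge module $\mu_*\JJ_m[m+1](-1)$ is pure of the same weight and has strict support $\Delta$. Formula (1) defines a morphism from it to $W_{m+3}Q_{m+2}$ over $\Delta^\circ$. This morphism extends to $X_{m+2}$, by the decomposition of the pure module $W_{m+3}Q_{m+2}$ according to strict support. The extension is equivariant, since $\G$ is connected. Now \eqref{E2.2} gives $\gamma$.

Let $\rho$ be the transpose of $\gamma$. It satisfies (1) by the projection formula, and (2) by duality.
\end{proof}

Since $H^*_\G(X_m\times\C,\JJ_m)=M_m$, we obtain $\C[\hbar]$-linear maps
\[
\gamma\colon M_m^j\to M_{m+2}^{j+2},\qquad \rho\colon M^j_{m+2}\to M^j_m.
\]
They are morphisms of real Hodge structures, of types $(1,1)$ and $(0,0)$; to see this, apply Lemma~\ref{lem2.3}(3) on the algebraic approximations to the Borel construction. We let $\rho=0$ on $M_0$ and $M_1$. The integral over the extra factor $\C$ is $\hbar^{-1}$, and $q$ has degree $d$. Therefore
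\begin{equation}\label{E2.4}
(\gamma u,v)=\hbar^{-1}(u,\rho v),\qquad \rho(1)=d\cdot1.
\end{equation}

Near a point of $\delta$, let $z_1,z_2$ be the two branch points that collide at $x$. The function $s=(z_1-z_2)^2$ has weight two and is a local equation of $\delta$. We need its behavior when a third branch point $z$ approaches $x$.

\begin{lemma}\label{lem2.5}
For $m=0,1$, the map $\nu$ is injective, and both $\widetilde\delta_m$ and the components of $Y_{m+2}$ that it meets are smooth. For $m=0$, the function $s$ is an equation of the image of $\nu$. For $m=1$, fix the component of $Y_1$ given by $\tau\in T$. The components of $\widetilde\delta_1$ over it are listed below, where $g$ is a reduced equation of the image, and congruences are taken where $x\neq z$.
\begin{enumerate}
\item[(a)] There is one component for each $\sigma\in T$ disjoint from $\tau$. On it, $q$ is an isomorphism and $s=g$.
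\item[(b)] There is one component for $\sigma=\tau$. On it, $q$ is an isomorphism and $s\equiv(x-z)^{-4}g \pmod{g^2}$.
\item[(c)] There are $n-2$ further components. On each, $q$ is a double cover given by $x-z=b_1^2/4$, and $s\equiv16b_1g\pmod{g^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The component of $Y_2$ given by $(\sigma,\sigma)$ is $X_2$, which settles the case $m=0$. For $m=1$, consider the component of $Y_3$ containing the triple $(\tau,\sigma,\sigma)$. Its product $\tau$ and the subgroup $\langle\tau,\sigma\rangle$ are braid invariants, so the different cases give different components.

In case (a) the component is $X_1\times X_2$. In case (b) it is $X_3$, and the equation is the discriminant $g=s\,(z-z_1)^2(z-z_2)^2$. Here $\nu$ is injective because a cubic has at most one multiple root.

In case (c), the group $\langle\tau,\sigma\rangle$ is one of the $n-2$ copies of $S_3$ containing $\tau$. Exactly eight triples generate it and have product $\tau$. Consider the covers of the line with coordinate $y$ given by
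\[
y=u^2+b_1u+b_2+b_3/u,
\]
where $b_1,b_2,b_3$ have weights $\frac12,1,\frac32$. The discriminant in $u$ of the polynomial $u^3+b_1u^2+(b_2-y)u+b_3$ is a cubic in $y$ with constant leading coefficient, so it defines a homogeneous map $\C^3\to X_3$. Only the origin maps to $3\cdot0$. Indeed, for $b_3\neq0$ the cover is connected and not totally ramified at infinity, so it has at least two finite branch points. For $b_3=0$ the branch divisor is $z+2x$, with
\[
z=b_2-b_1^2/4,\qquad x=b_2.
\]
Hence the map is finite, of degree $3!/(\frac12\cdot1\cdot\frac32)=8$. Number the sheets by $u\sim\sqrt y$, $u\sim-\sqrt y$ and $u\sim0$. The numbered cover determines the coordinate $u$, and hence $(b_1,b_2,b_3)$. So the component of $Y_3$ is this copy of $\C^3$.

The nodal divisor is $g=b_3=0$. For $b_1\neq0$ and small $b_3$, the two critical values near $b_2$ are $b_2\pm2\sqrt{b_1b_3}+O(b_3)$. This gives $s\equiv16b_1b_3\pmod{b_3^2}$.
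\end{proof}

Let $O\subset X_m\times\C$ be the open set of pairs $(D,x)$ such that $x$ has multiplicity at most one in $D$. On $O$ the finite map $\mu$ is locally injective, so there is a natural transformation $\mu^!\to\mu^*$.

\begin{lemma}\label{lem2.6}
Over $O$, the composite
\[
\JJ_m\xrightarrow{\ \gamma\ }\mu^!\II_{m+2}[2]\longrightarrow\mu^*\II_{m+2}[2]\xrightarrow{\ \rho\ }\JJ_m[2]
\]
is multiplication by $L_m\hbar$ in the equivariant derived category.
\end{lemma}

\begin{proof}
Let $\epsilon\in\{0,1\}$ be the multiplicity of $x$ in $D$. Near $(D,x)$, separate the branch points close to $x$ from the others. Then $q$ and $\nu$ become the products of the identity of $Y_{m-\epsilon}$ with the corresponding maps for $m=\epsilon$. By Lemma~\ref{lem2.5}, the following hold over $O$.
\begin{itemize}
\item $\widetilde\delta_m$ injects into $Y_{m+2}\times_{X_{m+2}}O$.
\item The intersection complex of $Y_{m+2}$ pulls back to that of $\widetilde\delta_m$.
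\item $\nu$ is locally a homeomorphism onto a principal divisor.
\end{itemize}
Let $\mathcal N$ be the line bundle on $\widetilde\delta_m|_O$ obtained by pulling back the line bundles of these local divisors. By Lemma~\ref{lem2.3}(2), $\gamma$ is $q^*$ followed by cup product with the class of the divisor in local cohomology. Likewise $\rho$ is $\nu^*$ followed by the trace $q_*$. The class of the divisor restricts to $c_1(\mathcal N)$, so our composite is $q_*\circ c_1(\mathcal N)\circ q^*$.

Let $H\subset O$ be the smooth divisor on which $x\in D$. Let $E_b$ and $E_c$ be the parts of its reduced preimage in $\widetilde\delta_m$ of types (b) and (c). Away from $H$, the function $s$ trivializes $\mathcal N^{-1}$. By Lemma~\ref{lem2.5}, this section has a pole of order four along $E_b$, a simple zero along $E_c$, and no other zeros or poles. As $s$ has weight two,
\[
c_1(\mathcal N)=2\hbar+4[E_b]-[E_c].
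\]

We have $q_*q^*=d$. Let $\kappa$ be the inclusion of $H$. The morphisms $q_*[E_b]q^*$, $q_*[E_c]q^*$ and $[H]$ all lift to $\Hom(\JJ_m,\kappa_*\kappa^!\JJ_m[2])$. By the product description, $\kappa^!\JJ_m[2]=\kappa^*\JJ_m$, and this is an intersection complex on $H$. So the lifts lie in $\End(\kappa^*\JJ_m)$ and are determined at a general point of $H$. There, each component of $E_b$ and $E_c$ maps with degree one under $q$. Hence
\[
q_*[E_b]q^*=[H],\qquad q_*[E_c]q^*=(n-2)[H].
\]
Finally, $H$ is the divisor of the function $\prod_{z\in D}(x-z)$, so $[H]=m\hbar$. The composite is therefore $2d\hbar+(4-(n-2))m\hbar=L_m\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm0.4}]
Let $\iota\colon X_m\to X_{m+2}$ be the map $D\mapsto D+2\cdot0$. Restricting $\rho$ to $X_m\times\{0\}$ gives a morphism $r\colon\iota^*\II_{m+2}\to\II_m$, which also induces $\rho$ on cohomology. The set $W=\mu^{-1}(\iota X_m)$ is the union of
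\[
W_1=X_m\times\{0\}\qquad\text{and}\qquad W_2=\{(D+2\cdot0,x)\}\cong X_{m-2}\times\C.
\]
The projection $W\to X_m$ is the identity on $W_1$ and is $\mu$ on $W_2$. The complex $\KK=\iota^*\mu_*\JJ_m$ is the direct image of $\JJ_m|_W$. Restriction to $W_1$ and to $W_2$ gives morphisms
\[
\varepsilon\colon\KK\to\II_m,\qquad \KK\to\KK_2:=\mu_*(\iota^*\II_m\boxtimes\C_\C).
\]
Consider the two composites
\begin{align*}
\alpha&\colon\ \KK\xrightarrow{\ \gamma\ }\iota^*\II_{m+2}[2]\xrightarrow{\ r\ }\II_m[2],\\
\beta&\colon\ \KK\longrightarrow\KK_2\xrightarrow{\ r\ }\mu_*\JJ_{m-2}\xrightarrow{\ \gamma\ }\II_m[2].
\end{align*}
A class $u\in M_m$ restricts to a class in $H^*_\G(\KK)$. The morphisms $\alpha$, $\beta$ and $\varepsilon$ send it to $\rho\gamma u$, $\gamma\rho u$ and $u$. So it suffices to prove that
\[
\vartheta:=\alpha-\beta-L_m\hbar\,\varepsilon
\]
is zero in the equivariant derived category.

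\smallskip
\emph{Step 1: $\vartheta$ factors through $\KK_2$.} Let $U_1\subset X_m$ be the open set where $0$ has multiplicity at most one. We have $W\setminus W_2=U_1\times\{0\}$, so there is a distinguished triangle $\KK_1\to\KK\to\KK_2$ in which $\KK_1$ is the extension by zero of $\II_m|_{U_1}$. By adjunction, a morphism out of $\KK_1$ is determined over $U_1$.

Over $U_1$ the sets $W_1$ and $W_2$ are disjoint, so $\KK=\II_m\oplus\KK_2$ there. On the first summand, $\beta=0$, $\varepsilon$ is the identity, and $\alpha$ is the restriction to $U_1\times\{0\}\subset O$ of the composite in Lemma~\ref{lem2.6}. So $\vartheta$ vanishes on $\KK_1$, and it factors through a morphism $\vartheta'\colon\KK_2\to\II_m[2]$. If $m<2$, then $\KK_2=0$ and we are done.

\smallskip
\emph{Step 2: $\vartheta'=0$.} Let $D\in X_{m-2}$ have exactly $p$ distinct nonzero points. Such divisors form a set of dimension $p$. By Theorem~\ref{thm1.5} and \eqref{E1.6}, the stalk of $\II_m[m]$ at $D+2\cdot0$ lies in degrees $\leq-p-2$. Hence $\iota^*\II_m[m-2]$ lies in perverse degrees $\leq0$, and so does $\KK_2[m-1]$. The latter is supported on the discriminant. By \eqref{E2.2}, we may regard $\vartheta'$ as a morphism of perverse sheaves
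\[
{}^pH^0(\KK_2[m-1])\longrightarrow Q_m.
\]
Let $R\subset Q_m$ be its image, and let $U_0\subset U_1$ be the open set of divisors not containing $0$.

Over $U_0$, the morphism $\vartheta'$ is the restriction of $\alpha-\beta$ to the summand $\KK_2$. At a point of $U_0\cap\Delta^\circ$, both $\alpha$ and $\beta$ are given by Lemma~\ref{lem2.3}(1). Each consists of the Gysin map for a node at $x\neq0$ and the restriction to a node at $0$, summed over the pairs of sheets at both points. The two divisors are transverse. The two pairs are chosen independently, because nodes have trivial monodromy. So $\alpha=\beta$ at such a point.

By Theorem~\ref{thm1.5}(3), the complex $\KK_2[m-1]$ restricts on $U_0$ to an intermediate extension from $U_0\cap\Delta^\circ$. It follows that $R|_{U_0}=0$. But $R$ is a subobject of $Q_m$, so its support is a union of strata of $X_m$. Every stratum is stable under translation of $\C$, and hence meets $U_0$. Therefore $R=0$.
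\end{proof}

\begin{remark}\label{rem2.7}
Here is a direct check for $n=2$. In this case $Y_m=X_m$ and $\rho$ is the identity of $\C[\hbar]$. The map $\gamma$ is multiplication by the class $(m+2)(m+1)\hbar$ of the discriminant. So the commutator is $((m+2)(m+1)-m(m-1))\hbar=(4m+2)\hbar$.
\end{remark}

\section{Positivity and Proof of Theorem~\ref{thm0.2} and Corollary~\ref{cor0.3}}\label{sec3}

We now combine Theorem~\ref{thm0.4} with the signs in Lemma~\ref{lem1.9}(2).

\begin{notation}[$\mathcal H_m$, $\langle\ ,\ \rangle$, $\bar\gamma$]\label{not3.1}
Put $\mathcal H_m=\bigoplus_kP^k_m$. Give it the positive definite inner product $\langle\ ,\ \rangle$ for which the summands are orthogonal and which equals $(-1)^k(\ ,\ )|_{\hbar=1}$ on $P^k_m$. A star denotes the adjoint for this inner product. By Lemma~\ref{lem1.9}(1), setting $\hbar=1$ turns $\gamma$ and $\rho$ into maps between the spaces $\mathcal H_m$. We write
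\[
\bar\gamma\colon\Tor^B_{i,m}\to\Tor^B_{i,m+2}
\]
for the reduction of $\gamma$ modulo $\hbar$. Note that it preserves the homological degree.
\end{notation}

\begin{lemma}\label{lem3.2}
There are linear maps $\sa\colon P^k_m\to P^k_{m+2}$ and $\se\colon P^k_m\to P^{k+1}_{m+2}$ with the following properties.
\begin{enumerate}
\item $\gamma=\sa+\se$ and $\rho=\sa^*-\se^*$. The map $\se$ is the restriction of $\bar\gamma$.
\item $\sa^*\se=\se\sa^*$.
\item For every $v\in\mathcal H_m$,
\[
\|\se v\|^2+\|\sa^*v\|^2=\|\sa v\|^2+\|\se^*v\|^2-L_m\|v\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem1.9}(1), $\gamma$ maps $P^k_m$ into $\bigoplus_{l\leq k+1}P^l_{m+2}$, and $\rho$ maps $P^l_{m+2}$ into $\bigoplus_{k\leq l}P^k_m$. By \eqref{E2.4} and orthogonality, the component of $\gamma$ from $P^k_m$ to $P^l_{m+2}$ vanishes for $l<k$. So $\gamma$ has only two components, $\sa$ and $\se$. Before setting $\hbar=1$ we have $\gamma v=\hbar\,\sa v+\se v$, which shows that $\se$ is the restriction of $\bar\gamma$. The form $(\ ,\ )$ has opposite signs on $P^k$ and $P^{k+1}$, so \eqref{E2.4} gives $\rho=\sa^*-\se^*$.

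Theorem~\ref{thm0.4} now reads $[\sa^*-\se^*,\sa+\se]=L_m$. Its components that raise $k$ and that preserve $k$ are
\begin{equation}\label{E3.3}
[\sa^*,\se]=0,\qquad [\sa^*,\sa]-[\se^*,\se]=L_m.
\end{equation}
These give (2) and (3).
\end{proof}

The equations \eqref{E3.3} have the form of the ADHM equations for instantons \cite{ADHM}. They will produce nonzero classes for $B$. The next lemma shows that these classes come from $A$.

\begin{lemma}\label{lem3.4}
The image of $\Tor^A\to\Tor^B$ is stable under $\bar\gamma$. Consequently, it contains $\se^kv$ for all $v\in P^0_i$ and all $k\geq0$.
\end{lemma}

\begin{proof}
The second statement follows from the first and Lemma~\ref{lem1.7}. For the first, put $G_m=\mu_*(F^A_m\boxtimes\C_\C[1])$. We show by induction on $m$ that the composite
\begin{equation}\label{E3.5}
G_m\xrightarrow{\ \pi_m\ }\mu_*\JJ_m[m+1]\xrightarrow{\ \gamma\ }F^B_{m+2}[1]
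\end{equation}
lifts to $F^A_{m+2}[1]$. The lemma then follows by taking cohomology and using Theorem~\ref{thm1.5}(2).

The morphism $\pi_{m+2}$ is surjective, because its target is an intermediate extension from $\Conf_{m+2}$. Let $K$ be its kernel. By Lemma~\ref{lem1.7} and Theorem~\ref{thm1.5}, $K$ is supported on the closed set $Z$ of divisors having a point of multiplicity at least five. If $m\leq2$, then $K=0$ and there is nothing to prove. In general, the obstruction to lifting \eqref{E3.5} is an element
\[
o\in\Hom(G_m,K[2])=\Hom(G_m|_Z,K[2]).
\]

Take $D=\sum_{r=1}^pm_rx_r\in Z$ with distinct $x_r$ and $m_1\geq5$. Its stratum has dimension $p$. The stalk of $G_m$ at $D$ is the direct sum, over those $r$ with $m_r\geq2$, of the stalks of $F^A_m[1]$ at $D-2x_r$. In each of these divisors $x_1$ has multiplicity at least three. We apply \eqref{E1.6}. The summand for $r=1$ lies in degrees $\leq-p-3$. In the other summands the point $x_r$ may disappear, and they lie in degrees $\leq-p-2$.

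Thus $G_m|_Z$ lies in perverse degrees $\leq-2$. Its restriction to the small diagonal $\Lambda=\{(m+2)x\}$ lies in perverse degrees $\leq-3$. In particular, $o$ is a morphism of perverse sheaves ${}^pH^{-2}(G_m|_Z)\to K$, and its vanishing can be checked locally.

Near a divisor $\sum_rm_rx_r\notin\Lambda$, decompose all the sheaves by Theorem~\ref{thm1.5}(3). Then $G_m$ is a direct sum indexed by the points $x_r$ with $m_r\geq2$. By Lemma~\ref{lem2.3}(2), on the summand for $x_r$ the morphism \eqref{E3.5} is, up to sign, the external product of \eqref{E3.5} for $m_r-2$ with the morphisms $\pi_{m_{r'}}$, $r'\neq r$. Since $m_r-2<m$, it lifts by induction. So $o$ vanishes outside $\Lambda$, and its image $K'$ is supported on $\Lambda$. But
\[
\Hom(G_m|_Z,K'[2])=\Hom(G_m|_\Lambda,K'[2])=0
\]
by the bound on perverse degrees. Hence $o=0$.
\end{proof}

When $n\geq7$, the number $L_m$ is eventually negative, and Lemma~\ref{lem3.2}(3) will show at once that $\se$ is injective on the kernel of $\sa^*$. When $n=6$ we have $L_m=30$ for all $m$, and a finer argument is needed.

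\begin{notation}[$w_{N,k}$, $p_{N,k}$, $S_N$]\label{not3.6}
Let $w_N\in P^0_{2N}$ be the constant function $d^{-N}$ on $Y_{2N}$. For $N,k\geq0$, put
\[
w_{N,k}=\se^kw_N\in P^k_{2N+2k},\qquad p_{N,k}=\|w_{N,k}\|^2.
\]
Let $S$ be the set of pairs $(N,k)$ with $w_{N,k}\neq0$, and put $S_N=\{(N',k)\in S\mid N'\leq N\}$.
\end{notation}

Since $Y_{2N}\to X_{2N}$ has degree $d^{2N}$, we have $p_{N,0}=1/(2N)!$. By \eqref{E2.4} and Lemma~\ref{lem3.2}(2), we have $\sa^*w_{N+1,k}=w_{N,k}$ and $\sa^*w_{0,k}=0$. So if $(N,k)\in S$, then $(N+1,k)\in S$, and also $(N,k-1)\in S$ when $k\geq1$.

\begin{lemma}\label{lem3.7}
Let $n=6$. There is no $\beta<3$ for which $|S_N|=O(N^\beta)$.
\end{lemma}

\begin{proof}
Make $S$ into a directed graph, with \emph{horizontal} edges $(N+1,k)\to(N,k)$ and \emph{vertical} edges $(N,k)\to(N,k+1)$. Give each edge the weight $p_{\mathrm{head}}/p_{\mathrm{tail}}$. Write $h_{N,k}=p_{N,k}/p_{N+1,k}$ for the horizontal weights. In particular, $h_{N,0}=(2N+1)(2N+2)$.

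Let $v=w_{N,k}\neq0$. We have $\langle\sa v,w_{N+1,k}\rangle=\|v\|^2$, and $\langle\se^*v,w_{N,k-1}\rangle=\|v\|^2$ if $k\geq1$. The Cauchy--Schwarz inequality and Lemma~\ref{lem3.2}(3) give
\[
\frac{p_{N,k+1}+p_{N-1,k}}{p_{N,k}}\ \geq\ \frac{p_{N,k}}{p_{N+1,k}}+\frac{p_{N,k}}{p_{N,k-1}}-30,
\]
where terms with a negative index are omitted. So at each vertex the incoming weight exceeds the outgoing weight by at most $30$. Summing over a finite set $R\subset S$, we obtain
\begin{equation}\label{E3.8}
(\text{weight entering }R)\ \leq\ (\text{weight leaving }R)+30\,|R|.
\end{equation}
Suppose that $30\,|S_M|\leq cM^\beta$ for all $M\geq1$, where $0<\beta<3$ and $c$ is a constant.

\smallskip
\emph{Step 1: Upper bounds.} No edge leaves $S_N$. So \eqref{E3.8} gives
\begin{equation}\label{E3.9}
\sum_kh_{N,k}\leq cM^\beta\qquad\text{for }N\leq M.
\end{equation}
No edge leaves the set $\{(N,k')\in S_M\mid k'>k\}$ either. So the vertical edge starting at $(M,k)$, if present, has weight at most $cM^\beta$. Therefore
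\begin{equation}\label{E3.10}
p_{M,k}\leq(cM^\beta)^k/(2M)!.
\end{equation}

\smallskip
\emph{Step 2: A lower bound.} Fix $N\geq1$. Let $R\subset S_N$ be the set of vertices reachable from $(N,0)$ along edges of weight at least $1$. Then $p\geq1/(2N)!$ on $R$. At most $2|R|$ edges leave $R$, and each has weight less than $1$. The edge of weight $h_{N,0}$ enters $R$. So \eqref{E3.8} gives
\[
32\,|R|\geq(2N+1)(2N+2).
\]
For each $k$, the set $R$ has at most $N+1$ vertices with second coordinate $k$. The values of $k$ that occur in $R$ form an interval starting at $0$. Hence for each $k<N/8$ there is some $N_k\leq N$ with $p_{N_k,k}\geq1/(2N)!$.

\smallskip
\emph{Step 3: Comparison.} Choose an integer $\lambda\geq2$ with $3/\lambda<3-\beta$, and put $M=\lambda N$. Take $N$ so large that $cM^\beta\leq N^4$. For $k<N/8$, Step~2 and \eqref{E3.10} give
\[
\prod_{N'=N_k}^{M-1}h_{N',k}=\frac{p_{N_k,k}}{p_{M,k}}\geq\frac{(2M)!}{(2N)!}\,N^{-4k}\geq N^{2M-3N}.
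\]
The number of factors lies between $N$ and $M$. By the inequality of arithmetic and geometric means, their sum is at least $N\cdot N^{2-3/\lambda}$. Summing over $k<N/8$ and using \eqref{E3.9}, we get
\[
\tfrac18N^{4-3/\lambda}\leq c\,(\lambda N)^{\beta+1}.
\]
This is false for large $N$, by the choice of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm0.2}]
By Lemmas~\ref{lem1.3}, \ref{lem1.9}(1) and~\ref{lem3.4}, the rank of \eqref{E1.1} in bidegree $(i,i+2k)$ is at least $\dim\se^k(P^0_i)$. So
\begin{equation}\label{E3.11}
\dim\Ext^{i,i+2k}_C(\kk,\kk)\geq\dim\se^k(P^0_i).
\end{equation}
We begin with part (2).

\smallskip
(2) The hypothesis says that $L_m<0$ for all $m\geq i$. Let $0\neq v\in P^0_i$ satisfy $\sa^*v=0$. By Lemma~\ref{lem3.2}(2), each $v_k=\se^kv$ also satisfies $\sa^*v_k=0$. Then Lemma~\ref{lem3.2}(3) gives
\[
\|v_{k+1}\|^2\geq-L_{i+2k}\|v_k\|^2.
\]
So $v_k\neq0$ for all $k$. Thus $\se^k$ is injective on the kernel of $\sa^*=\rho\colon P^0_i\to P^0_{i-2}$, and it remains to bound this kernel.

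The space $P^0_i$ consists of the real functions on the set of components of $Y_i$. Its dimension is $\dim\Tor^B_{i,i}=\dim(\EE_n^!)_i$, so the kernel has dimension at least $\dim(\EE_n^!)_i-\dim(\EE_n^!)_{i-2}$.

Next, exactly $i+1$ components of $Y_i$ consist of tuples with all entries in $\{(12),(34)\}$. By Lemma~\ref{lem2.3}(1),
\[
(\rho v)(\tau_1,\dots,\tau_{i-2})=\sum_{\sigma\in T}v(\tau_1,\dots,\tau_{i-2},\sigma,\sigma).
\]
So $\rho$ maps the functions supported on these $i+1$ components to functions supported on the $i-1$ analogous components of $Y_{i-2}$. Hence the kernel has dimension at least two. Now apply \eqref{E3.11}.

\smallskip
(1) For $n\geq7$, part (2) shows that $t_i(C)=\infty$ for large $i$. Let $n=6$. If $(N,k)\in S$, then $t_{2N}(C)\geq2N+2k$ by \eqref{E3.11}. Suppose that $t_i(C)=O(i^\theta)$ for some $\theta<2$; we may assume $\theta\geq1$. Then $|S_N|=O(N^{\theta+1})$, which contradicts Lemma~\ref{lem3.7}.
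\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor0.3}]
(1) If the cohomology algebra were finitely generated, it would have finitely many bihomogeneous generators, of bidegrees $(i_r,m_r)$ with $i_r\geq1$. Then $t_i(\EE_n)\leq i\cdot\max_r(m_r/i_r)$, contrary to Theorem~\ref{thm0.2}(1). A left or right Noetherian connected graded algebra is finitely generated, so the second assertion follows.

\smallskip
(2) For $n\leq5$ there are finitely many normal words. So there are finitely many minimal words that are not normal, and the reduced Gr\"obner basis is finite.

Conversely, suppose that there is a finite Gr\"obner basis, and let $D$ bound the degrees of the generators and of the leading words. Anick's resolution \cite{An} is a free graded resolution of $\kk$. Its $i$-th term has a basis of words, each covered by at most $i$ generators or leading words. Hence $t_i(\EE_n)\leq Di$, and Theorem~\ref{thm0.2}(1) gives $n\leq5$.

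\smallskip
(3) For $n=7$ we have $n(n-1)/(n-6)=42$, so Theorem~\ref{thm0.2}(2) applies. For $n>7$, sending $x_{ij}$ to zero whenever $\max(i,j)>7$ defines a retraction of $\EE_n$ onto $\EE_7$. So $\Ext^i_{\EE_7}(\kk,\kk)$ is a direct summand of $\Ext^i_{\EE_n}(\kk,\kk)$. Finally, $\kk$ is a finitely presented module on either side. Over a coherent algebra it would have a resolution by finitely generated free modules.
\end{proof}

\section{Further directions}\label{sec4}

\subsection{On the first infinite-dimensional cohomology group}
The bound $43$ in Corollary~\ref{cor0.3}(3) comes from discarding two nonnegative terms in Lemma~\ref{lem3.2}(3), and we do not expect it to be optimal. For $n=6$, our argument leaves open the possibility that every $t_i(\EE_6)$ is finite.

\begin{question}\label{que4.1}
Is $\EE_6$ of type $\mathrm{FP}_\infty$? For $n\geq7$, what is the least $i$ such that $\Ext^i_{\EE_n}(\kk,\kk)$ is infinite-dimensional?
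\end{question}

\subsection{On the finite-dimensional cases}
For $n\neq6$ we can write
\[
L_m=(6-n)\Big(m+\frac{\ell_n}2\Big),\qquad\text{where}\quad \ell_n=\frac{2n(n-1)}{6-n}.
\]
For $n=2,3,4,5$, the values of $\ell_n$ are $1,4,12,40$. These are exactly the top degrees of the algebras $\EE_n$ \cite{FK}.

\begin{question}\label{que4.2}
Does Theorem~\ref{thm0.4} lead to a uniform proof that $\EE_n$ is finite-dimensional with top degree $\ell_n$ for $n\leq5$?
\end{question}

\subsection{On other reflection groups}
The coefficient $6-n=4-(n-2)$ in Lemma~\ref{lem2.6} depends only on the number of copies of $S_3$ containing a given transposition. In an irreducible simply laced Weyl group with Coxeter number $h$, each reflection lies in $h-2$ reflection subgroups of type $A_2$. So the corresponding coefficient is $6-h$, which vanishes in types $A_5$ and $D_4$.

\begin{question}\label{que4.3}
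For which finite Coxeter groups does the quadratic cover of the Nichols algebra of reflections have finitely generated cohomology?
\end{question}

\end{document}
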